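\documentclass[a4paper,oneside,reqno]{amsart}
\usepackage{amsfonts,amssymb}
\usepackage{enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\sgn}{sgn}

\title[Dimension-free estimates on symmetric groups]
{On maximal functions over the conjugacy classes\\ of symmetric groups: dimension-free estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the maximal function over all conjugacy classes of the symmetric group $S_n$ is bounded on $\ell^p(S_n)$ for every $p\in(1,\infty]$ with a constant independent of $n$. The same holds uniformly over all irreducible Weyl groups. This gives dimension-free spherical and Hardy--Littlewood maximal inequalities for every bi-invariant metric on these groups. For classes of large support in $S_n$ the best constant tends to $2^{1/p}p/(p-1)$.
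\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivations and statement of the results}
Let $(X,\rho)$ be a finite metric space, and let $\mathcal S_rf(x)$ be the mean value of $f$ on the sphere $\{y\in X:\rho(x,y)=r\}$, whenever that sphere is non-empty. For $p\in(1,\infty]$ we denote by $C_p(X,\rho)$ the least constant such that
\begin{align}
\label{eq:sph}
\big\|\sup_{r\ge0}|\mathcal S_rf|\big\|_{\ell^p(X)}\le C_p(X,\rho)\|f\|_{\ell^p(X)}
\end{align}
for all $f\in\ell^p(X)$. A ball is a disjoint union of spheres, so \eqref{eq:sph} also controls the Hardy--Littlewood maximal function. We are interested in families of spaces for which $C_p(X,\rho)$ stays bounded as the dimension grows.

Estimates of this kind go back to Stein \cite{St} for the Euclidean balls in $\RR^d$, and to Bourgain \cite{Bo} for symmetric convex bodies. For the Euclidean balls in $\ZZ^d$, Bourgain, Mirek, Stein and Wr\'obel \cite{BMSW} treated dyadic radii and $p\ge2$. All radii and all $p>1$ were recently reached by Jin and Su \cite{JS} and by Hormozi, Niksi\'nski and Wr\'obel \cite{HNW}.

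Among finite spaces, the model case is the hypercube $\{0,1\}^N$ with the Hamming metric. Harrow, Kolla and Schulman \cite{HKS} bounded the constant in \eqref{eq:sph} independently of $N$ for $p=2$, and Krause \cite{Kr} did so for every $p>1$. Their theorem was extended to Cartesian powers of a complete graph by Greenblatt, Kolla and Krause \cite{GKK}, and to operator-valued functions by Gao and Xu \cite{GX}. On the other hand, Greenblatt \cite{Gr} found graphs whose Cartesian powers have exponentially large constants. The problem of deciding which families of finite graphs behave like the hypercube originates in \cite[Section 1.3]{HKS} and \cite{Gr}, where it is discussed for Cartesian powers.

The positive results of \cite{HKS,Kr,GKK,GX} concern products of abelian groups. The standard test case without a product structure is the symmetric group $S_n$, see for instance \cite{FKLM}. It carries two classical bi-invariant metrics \cite[Chapter 6]{Di}. The Hamming distance between $x$ and $y$ is the number of points moved by $x^{-1}y$, and the Cayley distance is the least number of transpositions with product $x^{-1}y$. Is $C_p(S_n,\rho)$ bounded in $n$ for these metrics? We have not found this instance of the problem stated in print. Nor do we know of an earlier bound better than the trivial one, $n^{1/p}$, even for $p=2$.

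We answer the question for all $p>1$ and for all bi-invariant metrics at once. For a finite group $G$ let $\Cl(G)$ be the set of its conjugacy classes, and put
\begin{align*}
A_{\cc}f(x)=\frac1{|\cc|}\sum_{g\in\cc}f(xg)\quad\text{for}\quad \cc\in\Cl(G),\ x\in G.
\end{align*}
We call $\sup_{\cc\in\Cl(G)}|A_\cc f|$ the class maximal function of $f$. For $G=S_n$ the supremum runs over all partitions of $n$, so the number of its parameters grows with $n$.

\begin{theorem}
\label{thm:main}
For every $p\in(1,\infty]$ there is a constant $C_p>0$, depending only on $p$, with the following property. If $G$ is a symmetric group, an alternating group, or any irreducible Weyl group, then for every $f\in\ell^p(G)$ we have
\begin{align}
\label{eq:main}
\big\|\sup_{\cc\in\Cl(G)}|A_\cc f|\big\|_{\ell^p(G)}\le C_p\|f\|_{\ell^p(G)}.
\end{align}
\end{theorem}

The spheres of the hypercube are among the conjugacy classes of the Weyl group of type $B_n$. Thus Theorem \ref{thm:main} extends the theorem of \cite{HKS,Kr}, which is one of the ingredients of our proof.

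The theorem also applies to perfect matchings of $2n$ points. The union of two such matchings consists of cycles of even length, a common edge being a cycle of length two. The half-lengths form a partition of $n$, called the type of the pair.

\begin{corollary}
\label{cor:main}
Let $p\in(1,\infty]$ and let $C_p$ be as in \eqref{eq:main}.
\begin{enumerate}[label*={\arabic*}.]
\item We have $C_p(G,\rho)\le C_p$ for every group $G$ in Theorem \ref{thm:main} and every bi-invariant metric $\rho$ on $G$. This covers the Hamming and Cayley metrics on $S_n$, and the word metric of any conjugation-invariant generating set.
\item For a function $F$ on the perfect matchings of $2n$ points, let $B_\mu F(M)$ be the mean of $F(M')$ over all $M'$ such that $(M,M')$ has type $\mu$. Then $\|\sup_{\mu}|B_\mu F|\|_{\ell^p}\le C_p\|F\|_{\ell^p}$.
\end{enumerate}
\end{corollary}

The hypotheses of Theorem \ref{thm:main} are needed. The class maximal function of the point mass at the identity equals $|\cc|^{-1}$ on each class $\cc$. Hence the constant in \eqref{eq:main} is at least
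\begin{align}
\label{eq:delta}
\Big(\sum_{\cc\in\Cl(G)}|\cc|^{1-p}\Big)^{1/p}.
\end{align}
This quantity is unbounded for the reducible Weyl groups $\ZZ_2^n$ and for the dihedral groups. For $p<3/2$ it is also unbounded for the simple groups ${\rm PSL}_2(q)$, which have $\gtrsim q$ classes of size $\lesssim q^2$.

The group $S_n$ has at least $e^{c\sqrt n}$ classes, and their sizes lie in $O(n\log n)$ dyadic ranges. The same example therefore shows that its weak type $(1,1)$ constant grows faster than any power of $n$. Taking $n=\lfloor(p-1)^{-1/2}\rfloor$ in \eqref{eq:delta}, we also see that $C_p$ grows faster than any power of $(p-1)^{-1}$ as $p\to1$.

Our second result shows that this rapid growth is due to the classes of small support. For $\cc\in\Cl(S_n)$ let $k(\cc)$ be the number of points moved by an element of $\cc$.

\begin{theorem}
\label{thm:large}
Let $p\in(1,\infty)$ and $k\ge2$. Let $\mathcal C_p(k)$ be the least constant such that
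\[
\big\|\sup_{\cc:\,k(\cc)\ge k}|A_\cc f|\big\|_{\ell^p(S_n)}\le\mathcal C_p(k)\|f\|_{\ell^p(S_n)}
\]
for all $n\ge k$ and $f\in\ell^p(S_n)$. There are $C,\delta>0$, depending only on $p$, such that
\begin{align}
\label{eq:large}
2^{1/p}\frac p{p-1}\le\mathcal C_p(k)\le2^{1/p}\frac p{p-1}+Ck^{-\delta}.
\end{align}
\end{theorem}

Our starting point is the way symmetry is used in \cite[Sections 2.2, 2.3 and 3.2]{BMSW}. There an average over a lattice ball is averaged once more over the permutations of the coordinates. This reduces it to averages in fewer variables, and to averages over spheres of a hypercube, whose multipliers are the Krawtchouk polynomials. We make both reductions with conjugation in place of the permutation of coordinates. In this form the device is also a relative of the method of rotations in \cite{St}. It permits us to replace the uniform measure on a class by \emph{any} probability measure carried by that class, and the work lies in choosing these measures well. We distinguish three cases.

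\subsection{The short-cycle case}
In Section \ref{sec:short} we consider classes whose cycles have length at most $L$. We cut the coordinates into blocks of size $L!$ and fill each block with cycles of one kind. The numbers of blocks of the different kinds are coupled, because their sum is fixed. We uncouple them by using the most frequent kind as a filler. What remains is a composition of boundedly many one-parameter maximal operators, each controlled by the spherical maximal operator of a hypercube. A multiparameter maximal function of a related sort on $\ZZ^d$ was studied by Niksi\'nski and Wr\'obel \cite[Theorem 1.5]{NW}.

\subsection{The long-cycle case}
In Section \ref{sec:long} we show that the lengths of the cycles longer than a threshold $K=K(p)$ hardly matter. If these cycles occupy $m$ points, we cut them into cycles of length between $K+1$ and $3K+2$. Characters of small degree do not detect the change. The remaining characters produce a maximal error of size $O(m^{-2})$ on $\ell^p$, by the estimates of Larsen and Shalev \cite{LaS} and of Liebeck and Shalev \cite{LiS}. This error is summable in $m$, and Theorem \ref{thm:main} follows.

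\subsection{The large-support case}
Theorem \ref{thm:large} is proved in Section \ref{sec:large}. At small scales the multipliers in \cite{BMSW} are approximated near the two frequencies $0$ and $(1/2,\ldots,1/2)$. For us the trivial character and the sign character take over this role, and the approximating operators are averages of martingales.

\subsection{Notation}
\begin{enumerate}[label*={\arabic*}.]
\item We write $\NN_n=\{1,\ldots,n\}$ and $\NN_0=\NN\cup\{0\}$. The symbol $A\lesssim_\theta B$ means that $A\le CB$ with $C$ depending only on $\theta$. All $\ell^p$ norms refer to counting measure.

\item For a real measure $\nu$ on a finite group $G$ we put $A_\nu f(x)=\sum_{g}\nu(g)f(xg)$, so that $A_{\nu*\nu'}=A_\nu A_{\nu'}$. The uniform probability measure on a set $E$ is $u_E$. We call $\nu$ symmetric if it is invariant under inversion, and central if it is invariant under conjugation.

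\item For a family $\calF$ of measures on $G$ we define
\[
\MM_p(\calF)=\sup_{\|f\|_{\ell^p(G)}\le1}\big\|\sup_{\nu\in\calF}|A_\nu f|\big\|_{\ell^p(G)}.
\]
This is the norm of a linear operator from $\ell^p$ to $\ell^p(\ell^\infty)$, so it can be interpolated in $p$. We write $\calF*\calG=\{\nu*\nu':\nu\in\calF,\ \nu'\in\calG\}$.

\item Let $\Gamma$ be one of the groups $\{1\}$ and $\{\pm1\}$, and let $W_n$ be the group of $n\times n$ monomial matrices with non-zero entries in $\Gamma$. Thus $W_n$ is $S_n$ or the Weyl group of type $B_n$. For $I\subseteq\NN_n$, the subgroup acting only on the coordinates in $I$ is $W_I$. Subgroups attached to disjoint sets commute elementwise.

\item The permutation underlying $g\in W_n$ is $\bar g$. A cycle of $\bar g$ has \emph{kind} $(j,\eta)$ if its length is $j$ and the product of the entries of $g$ along it is $\eta\in\Gamma$. Fixed points count as cycles. Two elements are conjugate exactly when they have the same number of cycles of each kind. In particular $u_\cc$ is symmetric for every $\cc\in\Cl(W_n)$, and all characters of $W_n$ are real.
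\end{enumerate}

\section{Estimates for the class maximal function: short cycles}
\label{sec:short}

The goal of this section is the following special case of Theorem \ref{thm:main}.

\begin{theorem}
\label{thm:short}
For every $p\in(1,\infty)$ and $L\in\NN$ there is a constant $B_{p,L}>0$ such that for all $n\in\NN$ we have
\[
\MM_p\big(\{u_\cc:\cc\in\Cl(W_n)\text{ has no cycle of length greater than }L\}\big)\le B_{p,L}.
\]
\end{theorem}

We first record the rules by which maximal norms will be handled. For a measure $\nu$ on $G$ let
\[
\nu^\natural(g)=\frac1{|G|}\sum_{\gamma\in G}\nu(\gamma^{-1}g\gamma),
\]
and let $\calF^\natural=\{\nu^\natural:\nu\in\calF\}$. If $\nu$ is a probability measure carried by a class $\cc$, then $\nu^\natural=u_\cc$.

\begin{lemma}
\label{lem:rules}
Let $p\in(1,\infty)$, and let $\calF,\calG$ be families of measures on a finite group $G$.
\begin{enumerate}[label=(\roman*)]
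\item We have $\MM_p(\calF\cup\calG)^p\le\MM_p(\calF)^p+\MM_p(\calG)^p$. In particular $\MM_p$ is subadditive.
\item If the measures in $\calF$ are non-negative, then $\MM_p(\calF*\calG)\le\MM_p(\calF)\MM_p(\calG)$.
\item If the measures in $\calF$ are carried by a subgroup $H$, then $\MM_p(\calF)$ has the same value on $G$ as on $H$.
\item We have $\MM_p(\calF^\natural)\le\MM_p(\calF)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is clear. Part (ii) follows from $|A_\nu A_{\nu'}f|\le A_\nu(\sup_{\nu''\in\calG}|A_{\nu''}f|)$. For (iii) we argue on each coset $xH$ separately. For (iv) put $f_\gamma(y)=f(y\gamma^{-1})$. Then
\[
A_{\nu^\natural}f(x)=\frac1{|G|}\sum_{\gamma\in G}\sum_{g\in G}\nu(g)f(x\gamma g\gamma^{-1})=\frac1{|G|}\sum_{\gamma\in G}A_\nu f_\gamma(x\gamma).
\]
We take the supremum over $\nu\in\calF$ and apply Minkowski's inequality, noting that $\|f_\gamma\|_{\ell^p}=\|f\|_{\ell^p}$.
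\end{proof}

The main step towards Theorem \ref{thm:short} is the next proposition.

\begin{proposition}
\label{prop:layout}
Let $p\in(1,\infty)$ and $N,T\in\NN$. Let $H_1,\ldots,H_N$ be subgroups of a finite group $G$ such that elements of different subgroups commute. For $i\in\NN_N$ and $\tau\in\NN_T$ let $\alpha_i^\tau$ be a symmetric central probability measure on $H_i$. Then there are probability measures $\nu_{\mathbf n}$, indexed by the vectors $\mathbf n\in\NN_0^T$ with $n_1+\ldots+n_T=N$, such that:
\begin{enumerate}[label*={\arabic*}.]
\item $\nu_{\mathbf n}$ is a convex combination of products $\alpha_1^{\tau_1}*\ldots*\alpha_N^{\tau_N}$ in which every $\tau\in\NN_T$ occurs exactly $n_\tau$ times among $\tau_1,\ldots,\tau_N$;
\item the family of all $\nu_{\mathbf n}$ satisfies $\MM_p(\{\nu_{\mathbf n}\})\lesssim_{p,T}1$.
\end{enumerate}
\end{proposition}

We postpone its proof and first derive the theorem.

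\begin{proof}[Proof of Theorem \ref{thm:short}]
There are $T=L|\Gamma|$ kinds of cycles of length at most $L$. We number them by $\tau\in\NN_T$, write $j_\tau$ for their lengths, and put $b=L!$. If a class $\cc$ has $m_\tau$ cycles of kind $\tau$, we write
\[
j_\tau m_\tau=bn_\tau+w_\tau,\quad\text{where}\quad n_\tau\in\NN_0,\quad 0\le w_\tau<b.
\]
Since $j_\tau$ divides $b$, it divides $w_\tau$. The vector $(w_\tau)$ takes at most $b^T$ values, so by Lemma \ref{lem:rules}(i) we may fix it. This fixes $w=\sum_\tau w_\tau$ and $N=\sum_\tau n_\tau=(n-w)/b$. If $N=0$ only one class remains, so we assume that $N\ge1$.

Partition $\NN_n$ into a set $I_0$ of size $w$ and sets $I_1,\ldots,I_N$ of size $b$. Fix $g_0\in W_{I_0}$ having $w_\tau/j_\tau$ cycles of kind $\tau$ in $I_0$, for every $\tau$. Let $\alpha_i^\tau$ be the uniform measure on the class of $H_i=W_{I_i}$ with $b/j_\tau$ cycles, all of kind $\tau$. Let $\nu_{\mathbf n}$ be given by Proposition \ref{prop:layout}.

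Every element in the support of $\delta_{g_0}*\nu_{\mathbf n}$ has $(w_\tau+bn_\tau)/j_\tau=m_\tau$ cycles of kind $\tau$. Therefore
\[
u_\cc=(\delta_{g_0}*\nu_{\mathbf n})^\natural,
\]
and the theorem follows from Lemma \ref{lem:rules}(ii) and (iv).
\end{proof}

\subsection{Analysis exploiting the hypercube}
We shall use the following theorem, whose proof rests on estimates for the Krawtchouk polynomials. We identify $\{0,1\}^N$ with the family of subsets of $\NN_N$.

\begin{theorem}[{\cite{HKS} for $p=2$, \cite{Kr} for $p>1$}]
\label{thm:cube}
For every $p\in(1,\infty)$ there is $Q_p\ge1$ such that for every $N\in\NN$ and every function $\phi$ on $\{0,1\}^N$ we have
\[
\sum_{V\subseteq\NN_N}\max_{0\le r\le N}\Big|\binom Nr^{-1}\sum_{|U|=r}\phi(V\triangle U)\Big|^p\le Q_p^p\sum_{V\subseteq\NN_N}|\phi(V)|^p.
\]
\end{theorem}

The next lemma transfers this inequality, with the same constant, to a choice between two measures in each block. The transference is of the type introduced by Calder\'on \cite{Ca}. To obtain an action of the hypercube we first enlarge the space.

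\begin{lemma}
\label{lem:two}
Let $H_1,\ldots,H_N$ be as in Proposition \ref{prop:layout}, and let $\alpha_i,\beta_i$ be symmetric central probability measures on $H_i$. For $0\le r\le N$ define
\begin{align}
\label{eq:sigma}
\sigma_r=\binom Nr^{-1}\sum_{\substack{U\subseteq\NN_N\\|U|=r}}\ \prod_{i\in U}\beta_i*\prod_{i\notin U}\alpha_i,
\end{align}
where the products are convolutions. Then $\MM_p(\{\sigma_0,\ldots,\sigma_N\})\le Q_p$.
\end{lemma}

\begin{proof}
Let $a_i$ and $b_i$, for $i\in\NN_N$, be independent random elements with laws $\alpha_i$ and $\beta_i$. Put $z_i=a_i^{-1}b_i$. By symmetry, $z_i$ has law $\alpha_i*\beta_i$ and $z_i^{-1}$ has law $\beta_i*\alpha_i$. These laws coincide, because $\alpha_i$ is central on $H_i$. So the $z_i$ are independent and each has a symmetric law.

Write $a=a_1\cdots a_N$ and $z_U=\prod_{i\in U}z_i$. Elements of different subgroups commute, so $\prod_{i\in U}b_i\prod_{i\notin U}a_i=az_U$. Consequently
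\[
A_{\sigma_r}f(x)=\EE\Big[\binom Nr^{-1}\sum_{|U|=r}f(xaz_U)\Big].
\]
We apply Jensen's inequality and substitute $y=xa$ under the expectation. This gives
\begin{align}
\label{eq:jensen}
\sum_{x\in G}\max_r|A_{\sigma_r}f(x)|^p\le\EE\sum_{y\in G}\max_r\Big|\binom Nr^{-1}\sum_{|U|=r}f(yz_U)\Big|^p.
\end{align}

Let $\Omega=G\times H_1\times\ldots\times H_N$, equipped with the product of counting measure and the laws of $z_1,\ldots,z_N$. Define
\[
\iota_i(y,z_1,\ldots,z_i,\ldots,z_N)=(yz_i,z_1,\ldots,z_i^{-1},\ldots,z_N).
\]
The maps $\iota_i$ are commuting involutions of $\Omega$. They preserve the measure, since the law of $z_i$ is symmetric. Put $\iota_U=\prod_{i\in U}\iota_i$ and $F(y,z_1,\ldots,z_N)=f(y)$. The right-hand side of \eqref{eq:jensen} equals $\|F^*\|^p_{L^p(\Omega)}$, where
\[
F^*(\omega)=\max_r\Big|\binom Nr^{-1}\sum_{|U|=r}F(\iota_U\omega)\Big|.
\]
For fixed $\omega$, Theorem \ref{thm:cube} applied to $\phi(V)=F(\iota_V\omega)$ yields
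\[
\sum_{V\subseteq\NN_N}F^*(\iota_V\omega)^p\le Q_p^p\sum_{V\subseteq\NN_N}|F(\iota_V\omega)|^p.
\]
Integrating over $\Omega$ we get $\|F^*\|_{L^p(\Omega)}\le Q_p\|F\|_{L^p(\Omega)}=Q_p\|f\|_{\ell^p}$, as required.
\end{proof}

\subsection{Separation of the parameters}
We now pass from two kinds of blocks to $T$ kinds.

\begin{proof}[Proof of Proposition \ref{prop:layout}]
Let $h=\max\{1,\lfloor N/T^2\rfloor\}$, so that
\[
h-1\le N/T^2\qquad\text{and}\qquad N/h\le2T^2.
\]
Given $\mathbf n$, choose $\tau_0$ with $n_{\tau_0}\ge N/T$, and put $N_\tau=h\lceil n_\tau/h\rceil$ for $\tau\ne\tau_0$. Then $n_\tau\le N_\tau\le n_\tau+h-1$, and hence
\begin{align}
\label{eq:room}
\sum_{\tau\ne\tau_0}N_\tau\le N-\frac NT+(T-1)\frac N{T^2}\le N.
\end{align}
We call $(\tau_0,(N_\tau)_{\tau\ne\tau_0})$ the layout of $\mathbf n$. Each $N_\tau/h$ is an integer between $0$ and $2T^2$, so there are at most $T(2T^2+1)^{T-1}$ layouts.

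Fix a layout. By \eqref{eq:room} there is a partition $\NN_N=J_1\cup\ldots\cup J_T$, depending only on the layout, with $|J_\tau|=N_\tau$ for $\tau\ne\tau_0$. Some of these sets may be empty. For $\tau\ne\tau_0$ and $0\le r\le N_\tau$ let $\sigma_r^\tau$ be the measure \eqref{eq:sigma} formed from the subgroups $H_i$ with $i\in J_\tau$, with $\beta_i=\alpha_i^\tau$ and $\alpha_i=\alpha_i^{\tau_0}$. If $J_\tau=\emptyset$, this is the point mass at the identity. For every $\mathbf n$ with the given layout we define
\[
\nu_{\mathbf n}=\prod_{i\in J_{\tau_0}}\alpha_i^{\tau_0}*\prod_{\tau\ne\tau_0}\sigma^\tau_{n_\tau}.
\]

In each term of this convex combination, an index $\tau\ne\tau_0$ is used by exactly $n_\tau$ of the subgroups, and all the other subgroups use $\tau_0$. This is the first assertion.

The first factor of $\nu_{\mathbf n}$ is a probability measure which depends only on the layout. By Lemma \ref{lem:two} and Lemma \ref{lem:rules}(ii), the measures $\nu_{\mathbf n}$ with a given layout have maximal norm at most $Q_p^{T-1}$. Summing over the layouts we obtain
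\[
\MM_p(\{\nu_{\mathbf n}\})\le T(2T^2+1)^{T-1}Q_p^{T-1}.\qedhere
\]
\end{proof}

\section{Estimates for the class maximal function: long cycles}
\label{sec:long}

In this section we remove the restriction on the lengths of the cycles. An element or a class of $W_m$ is \emph{$K$-long} if all of its cycles have length greater than $K$. Let $\pi(g)\in\Gamma$ be the product of the non-zero entries of $g$. Two elements or classes are \emph{similar} if they give the same values to the linear characters $g\mapsto\sgn\bar g$ and $\pi$. We set
\[
\mathcal D_{m,K}=\{u_\cc-u_{\cc'}:\cc,\cc'\in\Cl(W_m)\text{ are $K$-long and similar}\}.
\]

\begin{proposition}
\label{prop:long}
Let $p\in(1,2]$ and $K=\lceil8p/(p-1)\rceil$. Then for every $m>K$ we have
\begin{align}
\label{eq:long}
\MM_p(\mathcal D_{m,K})\lesssim_pm^{-2}.
\end{align}
\end{proposition}

Let us see how this estimate, together with Theorem \ref{thm:short}, gives the main results.

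\begin{proof}[Proof of Theorem \ref{thm:main}]
The case $p=\infty$ is trivial, so by interpolation we may assume that $p\in(1,2]$. We begin with $G=W_n$. Let $K$ be as in Proposition \ref{prop:long}, and let $L=3K+2$.

Take $\cc\in\Cl(W_n)$, and let $m=m(\cc)$ be the total length of its cycles longer than $K$. If $m=0$, put $\cc^\circ=\cc$. Otherwise $m>K$. The long cycles then determine a $K$-long class $\cc_1$ of $W_{\NN_m}=W_m$, and the other cycles determine a class $\cc_2$ of $W_{\NN_n\setminus\NN_m}$. We have $u_\cc=(u_{\cc_2}*u_{\cc_1})^\natural$.

If $\cc_1$ has a cycle of kind $(j,\eta)$ with $j>L$, we replace it by three cycles of kinds
\[
(K+1,1),\qquad(K+1,1),\qquad(j-2K-2,\eta).
\]
All three are longer than $K$. The total length, the parity of the number of cycles and the value of $\pi$ are unchanged. After finitely many steps we arrive at a $K$-long class $\cc_1^\circ$ of $W_m$ which is similar to $\cc_1$ and has no cycle longer than $L$. Let $\cc^\circ$ be the class of $W_n$ formed by the cycles of $\cc_1^\circ$ and $\cc_2$. Then
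\begin{align}
\label{eq:diff}
u_\cc-u_{\cc^\circ}=\big(u_{\cc_2}*(u_{\cc_1}-u_{\cc_1^\circ})\big)^\natural.
\end{align}

Now fix $m$. The measures $u_{\cc_2}$ are non-negative. By Theorem \ref{thm:short} and Lemma \ref{lem:rules}(iii) they form a family of maximal norm at most $B_{p,K}$; we may take $B_{p,K}\ge1$, which covers the case $m=n$. The differences $u_{\cc_1}-u_{\cc_1^\circ}$ belong to $\mathcal D_{m,K}$. Hence \eqref{eq:diff}, \eqref{eq:long} and Lemma \ref{lem:rules} give
\[
\MM_p(\{u_\cc-u_{\cc^\circ}:m(\cc)=m\})\le B_{p,K}\MM_p(\mathcal D_{m,K})\lesssim_pm^{-2}.
\]
No class $\cc^\circ$ has a cycle longer than $L$. Using Theorem \ref{thm:short} once more, we conclude that
\[
\MM_p(\{u_\cc:\cc\in\Cl(W_n)\})\lesssim_pB_{p,L}+\sum_{m>K}m^{-2}\lesssim_p1.
\]
This settles the Weyl groups of types $A$, $B$ and $C$.

The alternating groups and the Weyl groups of type $D$ have index two in some $W_n$. A class $\cc$ of such a subgroup makes up at least half of a class $\tilde\cc$ of $W_n$, so $u_\cc\le2u_{\tilde\cc}$. Extending $|f|$ by zero, we obtain \eqref{eq:main} with twice the constant. Only five irreducible Weyl groups remain, and for them \eqref{eq:main} is trivial.
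\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
For a bi-invariant metric, a sphere centered at the identity is a union of classes. Thus $\mathcal S_r$ is a convex combination of the operators $A_\cc$, which proves the first part.

For the second part let $M_0=\{\{i,n+i\}:i\in\NN_n\}$, and let $H$ be the stabilizer of $M_0$ in $S_{2n}$. Let $S_n\subseteq S_{2n}$ act on the first $n$ points, and let $\cc_\mu$ be its class of cycle type $\mu$. If $g\in\cc_\mu$, then $(M_0,gM_0)$ has type $\mu$. Moreover, $H$ acts transitively on the matchings $M'$ for which $(M_0,M')$ has type $\mu$, see \cite[Section VII.2]{Ma}. Putting $f(x)=F(xM_0)$ for $x\in S_{2n}$, we obtain
\[
B_\mu F(xM_0)=A_{u_H*u_{\cc_\mu}}f(x).
\]
Every matching is of the form $xM_0$ for exactly $|H|$ elements $x$. The claim now follows from Theorem \ref{thm:main} and Lemma \ref{lem:rules}(ii) and (iii).
\end{proof}

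\subsection{Some known estimates for characters}
We write $\Irr(G)$ for the set of irreducible characters of $G$, and $\chi_\lambda$ for the character of $S_m$ attached to a partition $\lambda$ of $m$.

\begin{theorem}[{\cite[Theorem 1.1]{LaS}}]
\label{thm:LaS}
Let $K\in\NN$ and $\varepsilon>0$. For all $m\in\NN$, all $\chi\in\Irr(S_m)$ and all $K$-long $g\in S_m$ we have
\[
|\chi(g)|\lesssim_{K,\varepsilon}\chi(1)^{\frac1{K+1}+\varepsilon}.
\]
\end{theorem}

The cited theorem gives $|\chi(g)|\le\chi(1)^{E(g)+o(1)}$, uniformly as $m\to\infty$; see also \cite[Section 1.2]{TT}. Here $E(g)=\sum_ie_i/i$, where $m^{e_1+\ldots+e_i}$ is the maximum of $1$ and the number of points in cycles of length at most $i$. For a $K$-long permutation $e_1=\ldots=e_K=0$, so $E(g)\le1/(K+1)$. Small values of $m$ are absorbed by the implied constant.

\begin{theorem}[{\cite[Theorem 1.1]{LiS}}]
\label{thm:LiS}
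For every $s>0$ and $m\in\NN$ we have
\[
\sum_{\chi\in\Irr(S_m)}\chi(1)^{-s}\lesssim_s1.
\]
\end{theorem}

If $\Gamma=\{\pm1\}$, the irreducible characters of $W_m$ are indexed by the pairs of partitions $(\lambda,\mu)$ with $|\lambda|+|\mu|=m$, see \cite[Section 5.5]{GP}. With $b=|\mu|$ they are induced from $W_{m-b}\times W_b$, and are given by
\begin{align}
\label{eq:typeB}
\chi(g)=\sum_{\substack{B\subseteq\NN_m,\ |B|=b\\\bar gB=B}}\chi_\lambda(\bar g|_{\NN_m\setminus B})\,\chi_\mu(\bar g|_B)\,\pi(g|_B),
\qquad\chi(1)=\binom mb\chi_\lambda(1)\chi_\mu(1).
\end{align}
Since $\binom mb\ge2^{\min\{b,m-b\}}$, Theorem \ref{thm:LiS} implies, for both choices of $\Gamma$, that
\begin{align}
\label{eq:zeta}
\sum_{\chi\in\Irr(W_m)}\chi(1)^{-s}\lesssim_s1\quad\text{for}\quad s>0.
\end{align}

\subsection{A dichotomy for characters}
A character either fails to distinguish similar $K$-long classes, or is very small on all of them compared with its degree.

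\begin{lemma}
\label{lem:dich}
Let $m>K\ge1$. Every $\chi\in\Irr(W_m)$ has at least one of the following properties.
\begin{enumerate}[label=(\alph*)]
\item We have $\chi(g)=\chi(g')$ whenever $g$ and $g'$ are $K$-long and similar.
\item We have $\chi(1)\ge K^{-K}m^{K/2}$, and $|\chi(g)|\lesssim_K\chi(1)^{3/K}$ for every $K$-long $g$.
\end{enumerate}
\end{lemma}

\begin{proof}
Neither property is affected if $\chi$ is multiplied by $\sgn$ or by $\pi$.

Suppose first that $W_m=S_m$ and $\chi=\chi_\lambda$. Multiplication by $\sgn$ transposes the diagram $\lambda$. So we may assume that its first row is at least as long as its first column, and then $\lambda_1\ge m^{1/2}$.

Let $\lambda_1\ge m-K$. By the determinantal formula \cite[Theorem 2.3.15]{JK}, $\chi_\lambda$ is an integer combination of the permutation characters on ordered partitions of $\NN_m$ whose first block has size at least $\lambda_1$. A $K$-long permutation has no invariant set of size between $1$ and $K$. Hence each of these permutation characters vanishes on the $K$-long permutations, unless the first block is all of $\NN_m$, in which case it is identically $1$. Thus $\chi_\lambda$ is constant on the $K$-long permutations, and (a) holds.

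Let $\lambda_1<m-K$. We claim that
\begin{align}
\label{eq:degree}
\chi_\lambda(1)\ge(\lambda_1/K)^K\ge K^{-K}m^{K/2}.
\end{align}
This is obvious if $\lambda_1<K$. Otherwise, take a subdiagram $\kappa$ of $\lambda$ consisting of the first row and $K$ further boxes. These boxes lie in the first $K$ columns. Place $1,\ldots,K$ at the beginning of the first row. Choose any $K$ of the remaining $\lambda_1$ numbers and place them in the lower rows in a standard way. Complete the first row in increasing order. We get $\binom{\lambda_1}K$ distinct standard tableaux of shape $\kappa$. Therefore $\chi_\lambda(1)\ge\chi_\kappa(1)\ge\binom{\lambda_1}K$, and \eqref{eq:degree} follows. Together with Theorem \ref{thm:LaS} this gives (b).

Suppose now that $\Gamma=\{\pm1\}$ and that $\chi$ is given by \eqref{eq:typeB}. Multiplication by $\pi$ interchanges $\lambda$ and $\mu$, so we may assume that $b\le m/2$. If $b=0$, then $\chi(g)=\chi_\lambda(\bar g)$ and we are in the previous case. If $1\le b\le K$, the sum in \eqref{eq:typeB} is empty for $K$-long $g$, and (a) holds.

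It remains to consider $K<b\le m/2$. Here $\chi(1)\ge\binom mb\ge\binom mK\ge(m/K)^K$. A $K$-long element $g$ has at most $m/K$ cycles, and an invariant set of size $b$ is a union of at most $b/K$ of them. With $t=b/m\le1/2$, the number of terms in \eqref{eq:typeB} is therefore at most
\[
t^{-b/K}(1+t)^{m/K}\le\Big(\frac{em}b\Big)^{b/K}\le\Big(\frac mb\Big)^{3b/K}\le\binom mb^{3/K}.
\]
The restrictions of $\bar g$ to $B$ and to its complement are $K$-long. By Theorem \ref{thm:LaS} each term is $\lesssim_K(\chi_\lambda(1)\chi_\mu(1))^{1/K}$ in absolute value. Hence $|\chi(g)|\lesssim_K\chi(1)^{3/K}$, and (b) holds.
\end{proof}

\subsection{Conclusion of the proof}
For $\chi\in\Irr(W_m)$ let $P_\chi$ be the operator $A_\nu$ with $\nu=\chi(1)\chi/|W_m|$. These operators are the mutually orthogonal projections of $\ell^2(W_m)$ onto its isotypic components. The orthogonality relations give
\begin{align}
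\label{eq:spec}
A_\cc=\sum_{\chi\in\Irr(W_m)}\frac{\chi(\cc)}{\chi(1)}P_\chi.
\end{align}
We shall sum over the characters as one does for random walks on groups \cite{Di,LiS}, now with $\ell^p$ operator norms.

\begin{proof}[Proof of Proposition \ref{prop:long}]
The mean of $|\chi|^2$ over $W_m$ is $1$, so the kernel of $P_\chi$ has $\ell^1$ norm at most $\chi(1)$. Interpolating with the $\ell^2$ bound we get
\begin{align}
\label{eq:proj}
\|P_\chi f\|_{\ell^p}\le\chi(1)^{2/p-1}\|f\|_{\ell^p}.
\end{align}
Let $\mathcal X$ be the set of characters that fail property (a) of Lemma \ref{lem:dich}. They all have property (b). By \eqref{eq:spec} we have, pointwise,
\[
\sup_{\nu\in\mathcal D_{m,K}}|A_\nu f|\lesssim_K\sum_{\chi\in\mathcal X}\chi(1)^{3/K-1}|P_\chi f|.
\]
Put $s=1-1/p$, so that $K\ge8/s$ and in particular $3/K\le s$. Using \eqref{eq:proj}, the degree bound in (b), and \eqref{eq:zeta}, we obtain
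\begin{align*}
\MM_p(\mathcal D_{m,K})&\lesssim_K\sum_{\chi\in\mathcal X}\chi(1)^{3/K-2s}\le\sum_{\chi\in\mathcal X}\chi(1)^{-s}\\
&\lesssim_Km^{-Ks/4}\sum_{\chi\in\Irr(W_m)}\chi(1)^{-s/2}\lesssim_pm^{-2}.
\end{align*}
This is \eqref{eq:long}, and the proof of Theorem \ref{thm:main} is now complete.
\end{proof}

\section{Estimates for the class maximal function: large supports}
\label{sec:large}

Here we prove Theorem \ref{thm:large}. We write $p'=p/(p-1)$ and regard $S_j$ as the subgroup of $S_n$ acting on $\NN_j$. For $2\le j\le n$ and $\eta=\pm1$ let $v_j^\eta$ be the uniform probability measure on the elements of $S_j$ with sign $\eta$. These measures approximate the classes of large support in the following sense.

\begin{proposition}
\label{prop:approx}
For every $p\in(1,\infty)$ there is $\delta>0$ such that for all $n\ge k\ge2$ the family
\[
\mathcal R_k=\big\{u_\cc-(v_{k(\cc)}^{\sgn\cc})^\natural:\cc\in\Cl(S_n),\ k(\cc)\ge k\big\}
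\]
satisfies $\MM_p(\mathcal R_k)\lesssim_pk^{-\delta}$.
\end{proposition}

\subsection{The upper bound}
The operator $A_{v_j^1}$ is the conditional expectation onto the functions that are right-invariant under the alternating subgroup of $S_j$. These subgroups increase with $j$, so Doob's inequality gives $\MM_p(\{v_j^1:2\le j\le n\})\le p'$. Since $v_j^{-1}=\delta_{(1\,2)}*v_j^1$, the same bound holds for the odd measures. By Lemma \ref{lem:rules}(i) and (iv),
\begin{align}
\label{eq:doob}
\MM_p\big(\{(v_j^\eta)^\natural:2\le j\le n,\ \eta=\pm1\}\big)\le2^{1/p}p'.
\end{align}
The upper bound in \eqref{eq:large} thus follows from Proposition \ref{prop:approx}.

\begin{proof}[Proof of Proposition \ref{prop:approx}]
Let $\mathcal E_j$ be the family of measures $u_\cc-v_j^{\sgn\cc}$ on $S_j$, where $\cc$ runs over the classes of $S_j$ without fixed points. The operator $A_{v_j^{\sgn\cc}}$ is the contribution of the two linear characters to \eqref{eq:spec}. We apply the Cauchy--Schwarz inequality to the remaining terms and use $\sum_\chi\|P_\chi f\|_{\ell^2}^2=\|f\|_{\ell^2}^2$. This gives
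\[
\MM_2(\mathcal E_j)^2\le\sum_{\chi(1)>1}\max_\cc\frac{|\chi(\cc)|^2}{\chi(1)^2}.
\]

Let $j\ge9$. The standard character and its product with $\sgn$ have degree $j-1$, and they take the values $\pm1$ on permutations without fixed points. Every other non-linear character has degree at least $j(j-3)/2$, see \cite{Ra}. By Theorem \ref{thm:LaS} with $K=1$ we have $|\chi(\cc)|\lesssim\chi(1)^{5/8}$. Theorem \ref{thm:LiS} now yields
\[
\MM_2(\mathcal E_j)^2\lesssim j^{-2}+\Big(\frac{j(j-3)}2\Big)^{-5/8}\sum_{\chi\in\Irr(S_j)}\chi(1)^{-1/8}\lesssim j^{-5/4}.
\]
The final bound is trivial for $j<9$.

We have $\mathcal R_k=(\bigcup_{k\le j\le n}\mathcal E_j)^\natural$, so Lemma \ref{lem:rules} gives $\MM_2(\mathcal R_k)\lesssim k^{-1/8}$. On the other hand, Theorem \ref{thm:main} and \eqref{eq:doob} show that $\MM_q(\mathcal R_k)\lesssim_q1$ for every $q\in(1,\infty)$. Interpolation finishes the proof.
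\end{proof}

\subsection{The lower bound}
We use the familiar device of imitating a martingale by frequencies of very different sizes. In this subsection $L^p$ norms are taken with respect to uniform probability measures. For a function $F$ on $\{\pm1\}^J$ let $F_j$ be its conditional expectation given the first $j$ coordinates. The dyadic maximal operator has norm exactly $p'$ on $L^p$, see for instance \cite{Me}. Hence, given $\varepsilon>0$, we can choose $J$ and $F$ with
\begin{align}
\label{eq:mart}
\big\|\max_{0\le j\le J}|F_j|\big\|_{L^p}>(p'-\varepsilon)\|F\|_{L^p}.
\end{align}

Let $R\ge2$ be an integer. Take disjoint sets $I_1,\ldots,I_J$ with $|I_j|=R^{2j}$ and with union $\NN_m$. For $w\in\{\pm1\}^m$ put
\[
y_j(w)=\prod_{i\in I_j}w_i\qquad\text{and}\qquad\Phi(w)=F(y_1(w),\ldots,y_J(w)).
\]
Let $T_t$ be the operator which resamples each coordinate of $w$ independently with probability $t$, and let $t_j=R^{-2j-1}$ for $0\le j\le J$. The product $\prod_{i\in S}y_i$ is an eigenfunction of $T_{t_j}$ with eigenvalue $(1-t_j)^{\sum_{i\in S}R^{2i}}$. This eigenvalue is at least $1-2/R$ if $S\subseteq\NN_j$, and at most $e^{-R}$ otherwise. Thus $T_{t_j}\Phi-F_j(y_1,\ldots,y_J)$ tends to zero uniformly as $R\to\infty$. The vector $(y_1,\ldots,y_J)$ is uniformly distributed, so by \eqref{eq:mart} we can fix $R$ such that
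\begin{align}
\label{eq:noise}
\big\|\max_{0\le j\le J}|T_{t_j}\Phi|\big\|_{L^p}>(p'-\varepsilon)\|\Phi\|_{L^p}.
\end{align}

For large $n$ and $x\in S_n$ define $w(x)=((-1)^{x(1)},\ldots,(-1)^{x(m)})$. Let $f(x)=\Phi(w(x))$ if $x$ is even, and $f(x)=0$ if $x$ is odd. For uniformly random $x$, the vector $w(x)$ is asymptotically uniform, and it is independent of $\sgn x$ once $n\ge m+2$. Hence
\begin{align}
\label{eq:half}
\lim_{n\to\infty}\|f\|_{L^p(S_n)}=2^{-1/p}\|\Phi\|_{L^p}.
\end{align}

Fix $j$ and $x$. Among the two classes of cycles of lengths $\lfloor t_jn\rfloor$ and $\lfloor t_jn\rfloor+1$, let $\cc$ be the one with $\sgn\cc=\sgn x$. For large $n$ we have $k(\cc)\ge k$. Let $g$ be uniform in $\cc$, so that $xg$ is even.

The support of $g$ is a uniformly random set of size $t_jn+O(1)$. In the limit, therefore, each point of $\NN_m$ is moved with probability $t_j$, independently of the others. With probability at least $1-m^2/(n-1)$, all the moved points of $\NN_m$ are sent outside $\NN_m$. Condition on this event and on the set of moved points of $\NN_m$. By conjugation invariance their images then form a uniformly random injection into $\NN_n\setminus\NN_m$. On that set $x$ takes $n/2+O(m)$ even values and $n/2+O(m)$ odd values. Since $(xg)(i)=x(g(i))$, we conclude that
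\[
A_\cc f(x)=T_{t_j}\Phi(w(x))+o(1)\quad\text{as}\quad n\to\infty,
\]
uniformly in $x$ and $j$. Consequently
\[
\liminf_{n\to\infty}\big\|\sup_{\cc:\,k(\cc)\ge k}|A_\cc f|\big\|_{L^p(S_n)}\ge\big\|\max_{0\le j\le J}|T_{t_j}\Phi|\big\|_{L^p}.
\]
Together with \eqref{eq:noise} and \eqref{eq:half} this gives $\mathcal C_p(k)\ge2^{1/p}(p'-\varepsilon)$. Letting $\varepsilon\to0$ we obtain the lower bound in \eqref{eq:large}, and Theorem \ref{thm:large} is proved. \qed

\begin{thebibliography}{99}

\bibitem{Bo} J. Bourgain, \emph{On high dimensional maximal functions associated to convex bodies}, Amer. J. Math. \textbf{108} (1986), 1467--1476.

\bibitem{BMSW} J. Bourgain, M. Mirek, E. M. Stein, B. Wr\'obel, \emph{On discrete Hardy--Littlewood maximal functions over the balls in $\ZZ^d$: dimension-free estimates}, arXiv:1812.00154.

\bibitem{Ca} A. P. Calder\'on, \emph{Ergodic theory and translation-invariant operators}, Proc. Nat. Acad. Sci. U.S.A. \textbf{59} (1968), 349--353.

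\bibitem{Di} P. Diaconis, \emph{Group representations in probability and statistics}, Institute of Mathematical Statistics, 1988.

\bibitem{FKLM} Y. Filmus, G. Kindler, N. Lifshitz, D. Minzer, \emph{Hypercontractivity on the symmetric group}, arXiv:2009.05503.

\bibitem{GX} L. Gao, B. Xu, \emph{Dimension-free maximal inequalities for noncommutative spherical means over cyclic groups}, arXiv:2511.13449.

\bibitem{GP} M. Geck, G. Pfeiffer, \emph{Characters of finite Coxeter groups and Iwahori--Hecke algebras}, Oxford University Press, 2000.

\bibitem{Gr} J. Greenblatt, \emph{Dimensionally exponential lower bounds on the $L^p$ norms of the spherical maximal operator for Cartesian powers of finite trees and related graphs}, arXiv:1509.02843.

\bibitem{GKK} J. Greenblatt, A. Kolla, B. Krause, \emph{Dimension-free $L^p$-maximal inequalities in $\ZZ_{m+1}^N$}, arXiv:1406.7229.

\bibitem{HKS} A. W. Harrow, A. Kolla, L. J. Schulman, \emph{Dimension-free $L_2$ maximal inequality for spherical means in the hypercube}, Theory Comput. \textbf{10} (2014), 55--75.

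\bibitem{HNW} M. Hormozi, J. Niksi\'nski, B. Wr\'obel, \emph{Dimension-free estimates for full discrete maximal functions associated with Euclidean balls and spheres}, arXiv:2609.10763.

\bibitem{JK} G. James, A. Kerber, \emph{The representation theory of the symmetric group}, Addison-Wesley, 1981.

\bibitem{JS} K. Jin, Q. Su, \emph{Full-radius dimension-free maximal inequalities for discrete Euclidean balls}, arXiv:2609.08433.

\bibitem{Kr} B. Krause, \emph{Dimension-free maximal inequalities for spherical means in the hypercube}, arXiv:1309.4466.

\bibitem{LaS} M. Larsen, A. Shalev, \emph{Characters of symmetric groups: sharp bounds and applications}, Invent. Math. \textbf{174} (2008), 645--687.

\bibitem{LiS} M. W. Liebeck, A. Shalev, \emph{Fuchsian groups, coverings of Riemann surfaces, subgroup growth, random quotients and random walks}, J. Algebra \textbf{276} (2004), 552--601.

\bibitem{Ma} I. G. Macdonald, \emph{Symmetric functions and Hall polynomials}, second edition, Oxford University Press, 1995.

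\bibitem{Me} A. D. Melas, \emph{The Bellman functions of dyadic-like maximal operators and related inequalities}, Adv. Math. \textbf{192} (2005), 310--340.

\bibitem{NW} J. Niksi\'nski, B. Wr\'obel, \emph{Dimension-free estimates for discrete maximal functions and lattice points in high-dimensional spheres and balls with small radii}, arXiv:2503.16952.

\bibitem{Ra} R. Rasala, \emph{On the minimal degrees of characters of $S_n$}, J. Algebra \textbf{45} (1977), 132--181.

\bibitem{St} E. M. Stein, \emph{Some results in harmonic analysis in $\RR^n$, for $n\to\infty$}, Bull. Amer. Math. Soc. \textbf{9} (1983), 71--73.

\bibitem{TT} L. Teyssier, P. Th\'evenin, \emph{Characters of symmetric groups: sharp bounds on virtual degrees and the Witten zeta function}, arXiv:2411.04347.

\end{thebibliography}

\end{document}
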